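\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\diam}{\mathrm{diam}}

\title{Approximation Schemes for Stochastic $k$-TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In stochastic $k$-TSP, a vehicle visits vertices with independent random rewards until it has collected $k$, and pays the length of its tour. We give a polynomial-time $(1+\epsilon)$-approximation to the optimal adaptive policy in Euclidean spaces of fixed dimension, in trees and in graphs of bounded treewidth. For planar and minor-free graphs the time is quasi-polynomial. The distributions are arbitrary and the target is not relaxed. Only constant factors were known before. The case of a star gives a PTAS for stochastic knapsack cover, which answers a question of Jiang and Zhao.
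\end{abstract}

\section{Introduction}
An instance of {\em stochastic $k$-TSP} consists of a set $V$ of $n$ vertices, a depot $r$, a metric $d$ on $V\cup\{r\}$ and an integer target $k$. Vertex $v$ holds a random reward $R_v\in\{0,1,\ldots,k\}$, which is revealed when $v$ is visited. The rewards are independent, and each distribution is given as a list of values and probabilities. Numbers are written in binary, and $N$ denotes the input size. An {\em adaptive policy} starts at $r$ and chooses each vertex using the rewards seen so far. Its run is {\em complete} once it has collected at least $k$ or has visited all of $V$, and it then returns to $r$. Let $\OPT$ be the least expected tour length of such a policy.

Ene, Nagarajan and Saket~\cite{ENS} introduced the problem, gave an $O(\log k)$-approximation, and asked for a constant factor, as is known for deterministic rewards~\cite{Garg}. Jiang, Li, Liu and Singla~\cite{JLLS} obtained one with a non-adaptive policy. Non-adaptive policies cannot come close to the optimum, because the adaptivity gap is at least $e$ already on stars~\cite{ENS}.

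On a star, the problem is {\em stochastic knapsack cover}, also called stochastic min-knapsack. The best known ratio there is $2$, due to Deshpande, Hellerstein and Kletenik~\cite{DHK} (see~\cite{ENS}). Jiang and Zhao~\cite{JZ} gave an approximation scheme when every item has unlimited copies, and asked whether one exists when each item can be used once.

We answer this question, and the answer extends well beyond stars.

\begin{theorem}\label{thm:main}
For every fixed $\epsilon>0$, stochastic $k$-TSP has a randomized adaptive policy of expected length at most $(1+\epsilon)\OPT$ whose running time is
\begin{enumerate}
\item[(i)] polynomial, if $d$ is Euclidean of fixed dimension or is the shortest-path metric of a given graph of bounded treewidth;
\item[(ii)] quasi-polynomial, if $d$ is the shortest-path metric of a given graph that excludes a fixed minor.
\end{enumerate}
In particular, stochastic knapsack cover has a PTAS.
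\end{theorem}

Thus Arora's PTAS for Euclidean $k$-TSP~\cite{Arora} extends to random rewards and adaptive tours. Some assumption on $d$ is needed, since the problem contains metric TSP, which is APX-hard~\cite{PY}. Our treatment of randomness and adaptivity is valid in every metric. The assumption is used only to solve one deterministic routing problem (Lemma~\ref{lem:list}).

We follow Bhalgat, Goel and Khanna~\cite{BGK}, Li and Yuan~\cite{LY}, and Fu, Li and Xu~\cite{FLX} in compressing a policy into a constant-size tree of blocks, which is then filled by dynamic programming. For knapsack problems, those papers relax the capacity so that sizes can be discretized. Here, relaxing the target can change the optimum by an unbounded factor (Example~1). The main new steps avoid any relaxation. Lemma~\ref{lem:margin} uses the randomness of the rewards to create a margin above the target. Lemma~\ref{lem:transfer} is an online coupling which, within that margin, replaces many small fluctuations by a few jumps.

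Several other ideas are borrowed. Randomly shifted restarts were used by Sitters~\cite{Sitters} for minimum latency. Our levels are a variance analogue of the critical scales of~\cite{JLLS}. Moment matching was used by De~\cite{De} for non-adaptive knapsack problems with exact capacity. The quantile shift in Lemma~\ref{lem:margin} resembles linear grouping~\cite{FL}. Lemma~\ref{lem:transfer} combines Lindeberg's replacement method with a stationary walk, a device also used in online discrepancy~\cite{LSS}. Rounding monotone value functions to step functions is standard; see~\cite{HKMOS}.

\section{Stochastic $k$-TSP Algorithm}
We call a procedure {\em efficient} if it meets the time bounds of Theorem~\ref{thm:main}. A {\em path} $P$ is a nonempty sequence of distinct vertices, and $d(P)$ is its length. For a function $f$ on vertices and a set or path $S$, we write $f(S)=\sum_{v\in S}f(v)$. Vertices at distance zero from $r$ can be visited first for free. So after scaling we assume that $d(r,v)\ge1$ for all $v\in V$ and that $\OPT\ge1$.

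The algorithm is built from policies that may give up and return to $r$. For a {\em horizon} $L>0$, the {\em value} of such a policy is
$$\E\big[\text{tour length}+L\cdot\one[\text{the run is not complete}]\big].$$
Let $\OPT_L$ be the least value of a policy whose tour length never exceeds $L$. Nearly all of the work goes into the next lemma.

\begin{lemma}\label{lem:main}
For every fixed $\gamma>0$ there is an efficient randomized policy that, given an instance and a horizon $L$, has value at most $\OPT_L+\gamma L$.
\end{lemma}

In Algorithm~\ref{alg:main}, the {\em residual instance} consists of the unvisited vertices and the remaining target, with rewards capped at that target.

\begin{algorithm}[h!]
\caption{Approximation scheme for stochastic $k$-TSP}\label{alg:main}
\begin{algorithmic}[1]
\STATE set $T\gets\lceil 6/\epsilon\rceil$, draw $u$ uniformly from $\{0,\ldots,T-1\}$, and let $L_j:=2^{(j-1)T+u}$.
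\STATE let $j^*\ge0$ be the first index with $L_{j^*}\ge 2\sum_v d(r,v)$.
\FOR{phase $j=0,1,\ldots,j^*$}
\STATE if the run is not complete, apply Lemma~\ref{lem:main} to the residual instance with $L=L_j$ and $\gamma=2^{-T-1}$.
\ENDFOR
\STATE if the run is still not complete, visit all remaining vertices.
\end{algorithmic}
\end{algorithm}

We first deduce Theorem~\ref{thm:main}. The number of phases is polynomial, so the algorithm is efficient. Let $C^*$ be the tour length of an optimal deterministic policy on the same rewards. Put $g_L(c)=c$ for $c\le L$, and $g_L(c)=2L$ for $c>L$.

At the start of a phase one could run the optimal policy from scratch, answering from memory at visited vertices and giving up before its tour would exceed $L$. Hence the residual instance has $\OPT_L\le\E[g_L(C^*)\mid\text{history}]$. Let $\Lambda_j$ be the distance traveled in phase $j$, and let $I_j$ indicate that the run is not complete before phase $j$. Since $\gamma L_j=L_{j-1}/2$, Lemma~\ref{lem:main} gives
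\begin{align*}
\E[\Lambda_j+L_jI_{j+1}]&\le\E\big[I_j\,(g_{L_j}(C^*)+L_{j-1}/2)\big]\\
&\le\E[L_{j-1}I_j]+\E\big[g_{L_j}(C^*)\,\one[C^*>L_{j-1}/2]\big].
\end{align*}
Sum over $j$. The penalties telescope, and the last one pays for the final line of the algorithm. So the expected length satisfies
$$\ALG\le 2^{-T}+\E\sum_j g_{L_j}(C^*)\,\one[L_j<2^{T+1}C^*].$$
Fix $C^*=c$. Each power of two is a horizon with probability at most $1/T$. The $T+1$ powers in $[c,2^{T+1}c)$ contribute $c$ each, and the smaller powers contribute at most $4c$ together. Therefore $\ALG\le 2^{-T}+(1+5/T)\OPT\le(1+\epsilon)\OPT$.

\medskip
The rest of this section proves Lemma~\ref{lem:main}. Rescale so that $L=1$, and assume that $1/\gamma\ge10$ is an integer. It suffices to reach value $\OPT_1+O(\gamma)$, where $O(\cdot)$ hides an absolute constant.

The proof has four steps. Lemma~\ref{lem:margin} makes the optimal policy overshoot the target by an amount comparable to the fluctuations it meets. Lemma~\ref{lem:transfer} moves to surrogate rewards, which differ from a default value at only a constant number of visited vertices in expectation. Lemmas~\ref{lem:blocks} and~\ref{lem:plan} compress the policy into a tree of constant size. Finally we search for a similar tree and run it on the real rewards. Four of these conversions each use up one fifth of the overshoot.

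The following constants depend only on $\gamma$; the absolute constant $C_0$ comes from~\eqref{eq:conc} below.
$$\eta=\gamma2^{-1/\gamma},\quad \rho=\gamma\eta,\quad A=\Big\lceil\frac{16C_0^2}{\rho^2}\Big\rceil,\quad M=\frac{20A}{\rho},\quad \delta=\frac{\gamma}{M},\quad H=\frac{M}{\gamma\delta^2},\quad \theta=\frac{\gamma\delta^2}{H}.$$

\subsection{Creating a Margin}
A {\em scale} is a power of two in $[1,nk]$. Let $m_v$ be the smallest median of $R_v$; it lies in the support. The {\em fluctuation} of $v$ at scale $s$ is
$$\phi_s(v):=\E\min\{(R_v-m_v)^2/s^2,\,1\}.$$
Note that $\phi_{2s}\le\phi_s\le4\phi_{2s}$. We use the following form of the Kolmogorov--Rogozin inequality.

\begin{theorem}[\cite{Esseen}]
There is an absolute constant $C$ such that for independent random variables $X_i$, independent copies $X_i'$, and all $s>0$ and $x$,
$$\Pr\Big[x\le\sum_iX_i\le x+s\Big]\le C\Big(\sum_i\E\min\{(X_i-X_i')^2/s^2,1\}\Big)^{-1/2}.$$
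\end{theorem}
If $m$ is a median of $X$, then $\Pr[|X-X'|\ge y]\ge\frac12\Pr[|X-m|\ge y]$. So with $C_0=\sqrt2\,C$, every $Q\subseteq V$ satisfies
\begin{equation}\label{eq:conc}
\Pr[x\le R(Q)\le x+s]\le C_0/\sqrt{\phi_s(Q)}.
\end{equation}

A {\em scaled policy} names a scale with each new vertex that it visits, and these scales never decrease. The {\em load} of a run is the sum of $\phi_s(v)$ over its vertex--scale pairs. Let $s$ be the last scale of the run, or $1$ if the run is empty. The run is an {\em $\alpha$-success} if it visits all of $V$ or collects at least $k-1+\alpha s$. Define
$$\val_\alpha:=\E\big[\text{tour length}+\one[\text{the run is not an $\alpha$-success}]\big].$$
Since rewards are integers, an $\alpha$-success with $\alpha>0$ is complete.

\begin{lemma}\label{lem:margin}
There is a randomized scaled policy with $\val_1\le\OPT_1+O(\gamma)$. Each of its runs has tour length at most $7$, load at most $M$, and at most $M$ distinct scales.
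\end{lemma}
\begin{proof}
{\em Pieces.} Go through the scales $s\ge2$ in decreasing order. While some set $Q$ of unassigned vertices lies on a closed walk of length at most $\rho$ and has $\phi_s(Q)\ge A$, declare $Q$ a {\em piece}, and assign {\em level} $s$ to $Q$ and its vertices. Vertices that are never assigned get level $1$. For every scale $s$ and every set $S$ on a closed walk of length at most $\rho$,
\begin{equation}\label{eq:level}
\text{if all vertices of $S$ have level at most $s$, then }\phi_s(S)<4A.
\end{equation}
Indeed $\phi_{2s}(S)<A$, either because $S$ was still unassigned after scale $2s$, or because $2s>nk$.

Let $Q$ be a piece of level $s$, and let $G$ be the quantile function of $R(Q)$. By~\eqref{eq:conc}, a closed interval of length $s$ has probability at most $\rho/4$. Hence $G(y)-G(y-\rho/2)>s$ for $\rho/2<y<1$. Draw $y$ uniformly, and shift it cyclically by $-\rho/2$ to obtain a second uniform variable. Apply $G$ to both, and sample a reward vector conditional on each sum. This couples $(R_v)_{v\in Q}$ with a vector $(R'_v)_{v\in Q}$ of the same product law, so that
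\begin{equation}\label{eq:shift}
\Pr[R(Q)\ge R'(Q)+s]\ge1-\rho/2.
\end{equation}
We use independent couplings for different pieces.

{\em The policy.} We simulate a deterministic policy $\pi^*$ that attains $\OPT_1$. Let $v_1,v_2,\ldots$ be the vertices it names, and let $\lambda_i\le1$ be the length of the walk $r,v_1,\ldots,v_i$. Step $i$ is a {\em checkpoint} if $i=1$ or $\lfloor\lambda_i/\eta\rfloor>\lfloor\lambda_{i-1}/\eta\rfloor$. There are at most $2/\eta$ checkpoints, and each $v_i$ is within distance $\eta$ of the vertex of the latest one.

Draw $\tau$ uniformly from $\{2^i\eta:0\le i<1/\gamma\}$. We keep a current scale $s$, initially $1$, and at most one {\em pending} piece. All visits are made at the current scale. To {\em harvest} the pending piece, we make a detour through all its vertices and then sample its vector $R'$ given $R$; the piece is then no longer pending. When $\pi^*$ announces $v_i$, or announces that it stops, we proceed as follows.
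\begin{enumerate}
\item If a piece has been pending since step $j$, and either $\pi^*$ stops or $\lambda_i>\lambda_j+\tau$, harvest it. If $\pi^*$ stops, return to $r$.
\item If $i$ is a checkpoint and some vertex within distance $\eta$ of $v_i$ has level above $s$, choose such a vertex of highest level. Raise $s$ to this level and make the piece of that vertex pending, in place of any earlier one. We call such a step a {\em record}.
\item Move to $v_i$, and harvest the pending piece if it contains $v_i$. Report $R'_{v_i}$ to $\pi^*$ if $v_i$ lies in a harvested piece, and report $R_{v_i}$ otherwise.
\end{enumerate}

Every visited vertex has level at most the current scale. So a piece is untouched when it becomes pending, and by rule~3 it is still untouched when it is harvested. Thus the choice between $R$ and $R'$ on a piece is made before anything in that piece is observed. It follows that the reported values have the true distribution. In particular, the run of $\pi^*$ has its usual law and is independent of $\tau$.

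{\em Success.} There are at most $2/\eta$ harvests. By~\eqref{eq:shift}, with probability at least $1-\gamma$, every harvested piece $Q$ has $R(Q)-R'(Q)$ at least its level. Assume this. Rewards are nonnegative, so we collect at least the total reported to $\pi^*$. If the final scale $s$ exceeds $1$, the piece of the last record has been harvested, and we collect at least $s$ more. In both cases our run is a $1$-success whenever the run of $\pi^*$ is complete.

{\em Length.} The harvests of rule~3 cost at most $2\rho/\eta=2\gamma$ together. A harvest of rule~1 costs at most $2(\tau+\eta)+\rho\le5\tau$. Call the differences of $\lambda$ between consecutive records {\em gaps}, and let $K_\tau$ count the gaps larger than $\tau$. Rule~1 harvests at most $1+K_\tau$ times. The gaps sum to at most $1$, so $\tau K_\tau\le1$. The possible values of $\tau$ below a given gap sum to at most twice that gap, so $\E[\tau K_\tau]\le2\gamma$. As $\tau\le\gamma$, the extra length is $O(\gamma)$ in expectation and never exceeds $6$.

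{\em Load.} Group the steps by the value of $\lfloor2\lambda_i/\rho\rfloor$. Each group lies on a closed walk of length at most $\rho$. It has a single scale, because $\eta$ is a multiple of $\rho/2$. The groups and the harvested pieces number at most $5/\rho$, and by~\eqref{eq:level} each adds less than $4A$ to the load. So the load is at most $M$. Finally, at most $1+2/\eta\le M$ scales are used.
\end{proof}

\subsection{Surrogate Rewards}
Fix a vertex $v$ and a scale $s$. Let $\mathcal E$ be the event $|R_v-m_v|\le\delta s$. Let $a_s(v)\ge0$ and $\sigma^2$ be the mean and variance of $R_v$ given $\mathcal E$. We have $\sigma^2<(\delta s)^2$, since $m_v$ is in the support. The {\em surrogate reward} $\hat R_{v,s}$ equals $R_v$ outside $\mathcal E$. On $\mathcal E$ it takes each of the two values $a_s(v)\pm\delta s$ with probability $\sigma^2/(2\delta^2s^2)$, and equals $a_s(v)$ otherwise. Given $\mathcal E$, the two rewards have the same mean and variance.

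Put $J_{v,s}:=\hat R_{v,s}-a_s(v)$, and say that $v$ {\em jumps} if $J_{v,s}\ne0$. Since $\Pr[\mathcal E]\sigma^2\le\E[(R_v-m_v)^2\one_{\mathcal E}]$,
\begin{equation}\label{eq:jump}
\Pr[J_{v,s}\ne0]=\Pr[\neg\mathcal E]+\frac{\Pr[\mathcal E]\,\sigma^2}{\delta^2s^2}\le\frac{\phi_s(v)}{\delta^2}.
\end{equation}
Let $s'\ge s$, and let $\mathcal E'\supseteq\mathcal E$ be the corresponding event. Given $\mathcal E'$, the reward lies in an interval of length $2\delta s'$, and $\mathcal E$ fails with probability at most $\Pr[\neg\mathcal E]$. Hence
\begin{equation}\label{eq:drift}
|a_{s'}(v)-a_s(v)|\le2\delta s'\Pr[\neg\mathcal E]\le2s'\phi_s(v)/\delta.
\end{equation}

In the {\em surrogate model}, visiting a new vertex $v$ at scale $s$ yields a fresh sample of $\hat R_{v,s}$. In the {\em real model} it yields $R_v$. Each model can simulate the other.

\begin{lemma}\label{lem:transfer}
Let $\pi$ be a scaled policy for one of the two models, with load always at most $3M$. In the other model one can follow the instructions of $\pi$, reporting a possible reward to it after each visit or else giving up, with the following guarantee. The simulated run can be coupled with a true run of $\pi$ so that, with probability $1-O(\gamma)$, the runs coincide and the collected and reported totals differ by at most one fifth of the last scale. The reports can be generated in polynomial time.
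\end{lemma}
\begin{proof}
Let $B_s$ be a sum of four independent uniform variables on $[0,s/40]$, independent of the rewards. Its density $f$ satisfies $\|f'''\|_1\le(80/s)^3$. Taylor's formula gives
$$\big\|f(\cdot-z)-f+zf'-\tfrac12z^2f''\big\|_1\le\tfrac16|z|^3\,\|f'''\|_1 .$$
Average this, given $\mathcal E$, over $z=R_v-a_s(v)$ and over $z=\hat R_{v,s}-a_s(v)$. The first two moments agree, and $|z|\le2\delta s$. Outside $\mathcal E$ the rewards are equal. So the total variation distance satisfies
\begin{equation}\label{eq:tv}
d_{\rm TV}(B_s+R_v,\;B_s+\hat R_{v,s})=O\big(\delta\Pr[\mathcal E]\,\sigma^2/s^2\big)=O(\delta\,\phi_s(v)).
\end{equation}
All real and surrogate rewards lie on a common rational grid of polynomial bit length. Round $B_s$ down to this grid. Rounding commutes with adding a reward, so \eqref{eq:tv} still holds. Now $B_s$ is a discrete variable in $[0,s/10]$, and its probabilities are integrals of an explicit piecewise cubic function.

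The simulation keeps a {\em buffer} $b$, which is drawn afresh from $B_s$ whenever $\pi$ starts using a new scale $s$. Suppose that $\pi$ names $(v,s)$. Let $X$ be the reward that $\pi$ expects, and let $X'$ be the reward in the model where we run it. We observe $X'=x'$ and form $y=b+x'$. We then sample a pair $(b_{\rm new},x)$ from the law of independent $(B_s,X)$ conditioned on $B_s+X=y$, giving up if this event is impossible. We report $x$ and replace $b$ by $b_{\rm new}$.

At each step $x'-x=b_{\rm new}-b$. So the differences at scale $s$ telescope to at most $s/10$ in absolute value. Scales are powers of two, so the total difference is at most one fifth of the last scale.

To analyze the reports, consider an auxiliary process. Before sampling $(b_{\rm new},x)$, it replaces $y$ by $y^*$, using an optimal coupling of the laws of $B_s+X'$ and $B_s+X$. We claim that in this process the buffer has law $B_s$ conditionally on all earlier reports and on the coins of $\pi$. Suppose that this holds before a step. Then $y$ has the law of $B_s+X'$, so $y^*$ has the law of $B_s+X$. Hence $b_{\rm new}$ and $x$ are independent, with laws $B_s$ and $X$. This proves the claim, and shows that the auxiliary process produces a true run of $\pi$.

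The simulation agrees with the auxiliary process until $y^*\ne y$ for the first time. By~\eqref{eq:tv} and the load bound, this ever happens with probability $O(\delta M)=O(\gamma)$.
\end{proof}

\subsection{Plans of Constant Size}
We now work in the surrogate model. A {\em block} is a path $P$ with a scale $s$ such that $|P|=1$ or $\phi_s(P)\le\theta$. Let $J(P)$ be the first nonzero $J_{v,s}$ along $P$, or $0$ if there is none.

A {\em block policy} adaptively visits disjoint blocks of nondecreasing scales. It always visits the whole block, and receives {\em credit} $a_s(P)+J(P)$. We define its $\val_\alpha$ with credit in place of reward.

\begin{lemma}\label{lem:blocks}
There is a block policy with $\val_{3/5}\le\OPT_1+O(\gamma)$. Each of its runs has tour length at most $8$, load at most $2M$, and at most $D:=H+M+1+(4M+8)/\theta$ blocks.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:transfer} to the policy of Lemma~\ref{lem:margin}, and fix the coins. This gives a deterministic policy $\pi$ for the surrogate model with $\val_{4/5}\le\OPT_1+O(\gamma)$ and the same bounds on length, load and number of scales. By~\eqref{eq:jump} it sees at most $M/\delta^2=\gamma H$ jumps in expectation. So we may make it stop at its $H$-th jump, which increases its value by at most $\gamma$.

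The block policy simulates $\pi$ in rounds. In each round, consider the route that $\pi$ would take from now on if no further jump occurred. Delete from it the vertices we have already visited. If nothing is left, advance $\pi$ to the end of the route and stop. Otherwise visit the longest prefix $P$ that has a single scale, is a block, and has $d(P)\le\theta$. Advance $\pi$ through the first vertex of $P$ that jumps, or through the last vertex of $P$ if none does. Whenever $\pi$ passes a deleted vertex, we tell it that there was no jump.

Call the vertices of a block after its first jump {\em leftovers}. Only leftovers are ever deleted. They come from at most $H$ blocks, so their total load is at most $H\theta$, and they add at most $2H\theta\le\gamma$ to the tour length of $\pi$. This gives the bounds on load and length.

The simulation differs from a true run of $\pi$ only in that leftovers get no fresh sample when $\pi$ reaches them. It reaches them at scales no smaller than the ones we used. So by~\eqref{eq:jump} the two runs can be coupled to agree except with probability $H\theta/\delta^2=\gamma$.

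Let $s$ be the last scale of $\pi$, which is at least our last scale. We visit every vertex that $\pi$ visits, and we are credited with the same jumps. Leftovers that $\pi$ never reaches have nonnegative credit. By~\eqref{eq:drift}, the other leftovers lose at most $2sH\theta/\delta\le s/5$ together. So a $4/5$-success of $\pi$ is a $3/5$-success of the block policy.

It remains to count blocks. At most $H+M+1$ blocks contain a jump, precede a change of scale, or come last. Any other block $P$ is followed by a vertex $v$ that could not be added to it. Thus $\phi_s(P)+\phi_s(v)>\theta$, or the path $P$ extended by $v$ is longer than $\theta$. The first case occurs at most $4M/\theta$ times and the second at most $8/\theta$ times.
\end{proof}

A {\em plan} is a rooted tree in which each internal node $b$ has a block $P_b$ of scale $s_b$ and {\em thresholds} $-\infty=y_0<y_1<\cdots$, one for each child. Along each root--leaf path the blocks are disjoint and the scales are nondecreasing. At node $b$ the plan visits $P_b$, finds the largest $y_i\le J(P_b)$, takes credit $a_{s_b}(P_b)+y_i$, and moves to child $i$. So the leaf reached determines the tour, the credit, and whether the run is a $3/5$-success.

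\begin{lemma}\label{lem:plan}
There is a plan with $\val_{3/5}\le\OPT_1+O(\gamma)$ and at most $h$ nodes, where $h$ depends only on $\gamma$. Each run has tour length at most $8$ and load at most $2M$. Each finite threshold is a possible value of some $J_{v,s}$.
\end{lemma}
\begin{proof}
Consider block policies that obey the three bounds of Lemma~\ref{lem:blocks}. For a list $\mathcal P$ of visited blocks and a real number $c$, let $\Phi(\mathcal P,c)\in[0,9]$ be the best final $\val_{3/5}$ attainable after visiting $\mathcal P$ with credit $c$. By backward induction, $\Phi$ is nonincreasing in $c$. Lemma~\ref{lem:blocks} gives $\Phi(\emptyset,0)\le\OPT_1+O(\gamma)$.

We build the plan from the root. At state $(\mathcal P,c)$, make a leaf if stopping is optimal. Otherwise take an optimal next block $P$, of scale $s$, and append it to get $\mathcal P'$. Group the possible values $y$ of $J(P)$ by
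$$\big\lfloor (D/\gamma)\cdot\Phi(\mathcal P',\,c+a_s(P)+y)\big\rfloor .$$
There are at most $9D/\gamma+1$ groups, and by monotonicity each consists of consecutive values. Use their minima as the finite thresholds, and continue from the rounded credits. Child $0$ is never reached and is a leaf. Each of the at most $D$ levels loses at most $\gamma/D$.
\end{proof}

\subsection{Finding a Plan}
Let $X$ be the set of vertices within distance $4$ of $r$. It contains all blocks of the plan in Lemma~\ref{lem:plan}. A {\em path system} on a rooted tree assigns a path $P_b$ in $X$ to each internal node $b$, so that $P_b$ and $P_c$ are disjoint whenever $b$ is a proper ancestor of $c$. The next lemma is proved in Section~\ref{sec:metric}.

\begin{lemma}\label{lem:list}
Fix $h$, $p$ and $\xi\in(0,1)$. Given a rooted tree with at most $h$ nodes and functions $f_1,\ldots,f_p:X\to[-1,1]$, an efficient randomized algorithm lists path systems with the following property. For each fixed path system $(P_b)$ with all $d(P_b)\le8$, with probability at least $1-\xi$ the list contains a system $(P'_b)$ such that, for all $b$ and $j$,
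\begin{enumerate}
\item[(a)] $P'_b$ has the same first and last vertex as $P_b$, and $d(P'_b)\le d(P_b)+\xi$;
\item[(b)] $|f_j(P'_b)-f_j(P_b)|\le\xi$.
\end{enumerate}
\end{lemma}

One difficulty remains. The medians can be exponentially larger than the margin, so matching their sums approximately is not enough. We make up the error from a few spare vertices near the tour.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Take the plan of Lemma~\ref{lem:plan}, and put $g=\lceil\log_2(1/\gamma)\rceil$, $\zeta=\gamma/(2gh)$ and $\xi=\theta/h^2$. In each block choose a set $Z_b\subseteq P_b$ of at most $8/\zeta+1$ {\em landmarks}, so that every vertex of $P_b$ is within distance $\zeta$ of $Z_b$. For each leaf $\ell$ define the following.
\begin{itemize}
\item $U_\ell$ is the union of the blocks above $\ell$, and $Y_\ell\supseteq U_\ell$ is the set of vertices within distance $\zeta$ of their landmarks.
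\item The {\em reserve} $W_\ell$ consists of the $g$ vertices of $Y_\ell\setminus U_\ell$ with largest medians, or of all of them if there are fewer than $g$.
\item $\mu_\ell$ is the smallest median in $W_\ell$ if $|W_\ell|=g$, and is $0$ otherwise.
\item $F_\ell=\{v\in Y_\ell\setminus W_\ell:m_v>\mu_\ell\}$.
\end{itemize}
Then $F_\ell\subseteq U_\ell$, and $m_v\le\mu_\ell$ for all $v\in U_\ell\setminus F_\ell$. Also $\Pr[R(W_\ell)\ge\mu_\ell]\ge1-2^{-g}\ge1-\gamma$.

{\em Enumeration.} The algorithm tries all choices of the tree, the scales, the thresholds, and the sets $Z_b$ and $W_\ell$. There are polynomially many choices, and each determines $Y_\ell$, $\mu_\ell$ and $F_\ell$. For each choice it applies Lemma~\ref{lem:list} to these functions of $v$:
\begin{itemize}
\item the constant $1$, and the indicators of all the sets $Z_b$, $W_\ell$ and $F_\ell$;
\item for each internal node $b$, the functions $\phi_{s_b}(v)$ and $(a_{s_b}(v)-m_v)/s_b$;
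\item for each $b$ and each interval $I=[y_i,y_{i+1})$ defined by its thresholds (the last one is unbounded), the function $\Pr[J_{v,s_b}\in I\setminus\{0\}]$;
\item for each leaf $\ell$, the function $\psi_\ell(v)=\min\{m_v/\mu_\ell,1\}\cdot\one[v\notin F_\ell]$, taken to be $0$ if $\mu_\ell=0$.
\end{itemize}
The number of functions depends only on $\gamma$.

Each listed system $(P'_b)$ defines a scaled policy $\pi'$ for the surrogate model: at node $b$ it visits $P'_b$ at scale $s_b$, and branches by comparing $J(P'_b)$ with the thresholds. The corresponding {\em candidate} runs $\pi'$ on the real rewards using Lemma~\ref{lem:transfer}. At each landmark it also makes detours to all unvisited reserve vertices, of any leaf, within distance $\zeta$. Their rewards are kept from the simulation unless $\pi'$ later asks for them. The detours cost at most $2\zeta gh=\gamma$. The candidate gives up before its tour length would exceed $10$.

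\begin{claim}\label{cl:candidate}
If the choice is correct and $(P'_b)$ satisfies (a) and (b), then the candidate has value at most $\OPT_1+O(\gamma)$.
\end{claim}
\begin{proof}
By~(a), the tour of $\pi'$ for any leaf is at most $h\xi\le\gamma$ longer than that of the plan. So the limit of $10$ is never reached. By~(b), the load of $\pi'$ is at most $3M$, and the integer-valued functions are matched exactly. Let $U'_\ell$ be the union of the new paths above $\ell$. These paths are disjoint, so
$$|P'_b|=|P_b|,\qquad Z_b\subseteq P'_b,\qquad |U'_\ell|=|U_\ell|,\qquad F_\ell\subseteq U'_\ell,\qquad W_\ell\cap U'_\ell=\emptyset .$$

We first couple $\pi'$ with the plan. For a path $P$ at a given scale, let $q(P)$ be the sum of its jump probabilities. Put $e(P)=q(P)^2$ if $|P|>1$, and $e(P)=0$ otherwise. Two vertices of $P$ jump with probability at most $e(P)$. Moreover,
$$\sum_I\Big|\Pr[J(P)\in I\setminus\{0\}]-\sum_{v\in P}\Pr[J_{v,s}\in I\setminus\{0\}]\Big|\le e(P),$$
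because the left side is the expected number of jumps after the first. Hence the laws of the child chosen at $b$ by the plan and by $\pi'$ are within total variation distance $e(P_b)+e(P'_b)+h\xi$. Old and new paths with more than one vertex have fluctuation at most $2\theta$. So by~\eqref{eq:jump}, along any root--leaf path,
$$\sum_b\big(e(P_b)+e(P'_b)\big)\le\frac{2\theta}{\delta^2}\cdot\frac{5M}{\delta^2}=10\gamma^2 .$$
Couple the two runs node by node. With probability $1-O(\gamma)$ they reach the same leaf $\ell$, and no path visited by $\pi'$ has two jumps.

Assume this, and assume that $\ell$ is a $3/5$-success of the plan, with last scale $s$. If $U_\ell=V$ then $U'_\ell=V$. Otherwise the credit at $\ell$ is at least $k-1+3s/5$. The sums of medians satisfy
$$m(U'_\ell)\ge m(F_\ell)+\mu_\ell\,\psi_\ell(U'_\ell)\ge m(F_\ell)+\mu_\ell\,(\psi_\ell(U_\ell)-h\xi)\ge m(U_\ell)-\mu_\ell .$$
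The sum of the terms $a_{s_b}(v)-m_v$ changes by at most $h\xi s\le s/5$, and each $J(P'_b)$ is at least the threshold credited. So $\pi'$ collects surrogate reward at least $k-1+2s/5-\mu_\ell$.

By Lemma~\ref{lem:transfer}, outside a further event of probability $O(\gamma)$, the candidate follows this run of $\pi'$. It then visits all of $V$, or else $R(U'_\ell)\ge k-1+s/5-\mu_\ell$. It also visits $W_\ell$, since it passes all landmarks above $\ell$. Whether the simulation ends at $\ell$ depends only on its coins and on the rewards in $U'_\ell$, which is disjoint from $W_\ell$. So $R(W_\ell)\ge\mu_\ell$ holds at the leaf reached, except with probability $\gamma$. The total real reward then exceeds $k-1$, and the run is complete.

Thus both the expected length and the failure probability exceed those of the plan by $O(\gamma)$.
\end{proof}

Add the policy that gives up at once to the candidates. The cost of any run of a candidate lies in $[0,11]$. By Hoeffding's inequality, we can efficiently estimate all their values to within $\gamma$, with probability $1-\gamma$, by simulating them on sampled rewards. We then execute the candidate with the best estimate. By Claim~\ref{cl:candidate}, the resulting policy has value at most $\OPT_1+O(\gamma)+11(\gamma+\xi)=\OPT_1+O(\gamma)$.
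\end{proof}

{\sc Example 1.} Small fluctuations cannot simply be ignored. Consider knapsack cover with $2k$ items of cost $1/(2k)$ and reward uniform on $\{0,1\}$, and one item of cost $K>1$ and reward $k$. Fix $K$ and $\epsilon$, and let $k\to\infty$. If rewards are replaced by their means, or if the target is lowered to $(1-\epsilon)k$, the optimum is at most $1+o(1)$. In the true instance the cheap items fall short with probability $1/2-o(1)$, so the optimum is at least $(1/2-o(1))K$.

\section{Computing Path Systems}\label{sec:metric}
It remains to prove Lemma~\ref{lem:list}. A {\em hierarchy} on $X$ is a binary tree with leaf set $X$, and a {\em cluster} is the set of leaves below a node. A path is {\em $t$-light} if it meets each cluster in at most $t$ maximal subpaths. A {\em reordering} of a path has the same vertex set, the same first vertex and the same last vertex.

\begin{lemma}\label{lem:light}
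Fix $\omega\in(0,1)$. For the metrics of Theorem~\ref{thm:main}, one can sample a hierarchy on $X$ in polynomial time so that every path $P$ in $X$ has a $t$-light reordering $\tilde P$ with
$$\E\max\{d(\tilde P)-d(P),0\}\le\omega\,(d(P)+\diam X).$$
Here $t$ is a constant in case (i) and is polylogarithmic in $N$ in case (ii).
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
Sample a hierarchy with $\omega=\xi^2/(32h)$. We have $\diam X\le8$. By Markov's inequality, with probability at least $1-\xi$ every $P_b$ has a $t$-light reordering $\tilde P_b$ of length at most $d(P_b)+\xi/2$. Round distances up to multiples of $\xi/(2n)$, and round the functions $f_j$ down to multiples of $\xi/n$.

A partial solution for a cluster gives each internal node $b$ at most $t$ disjoint paths inside the cluster, with no vertex shared between $b$ and a proper ancestor of $b$. Its {\em state} records, for each $b$, the first and last vertices of these paths, their total rounded length (at most $9$), and their total rounded value under each $f_j$. There are $N^{O(h(t+p))}$ states.

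We compute states bottom-up and keep one partial solution for each. Single vertices are immediate. For a larger cluster, try every pair of states of its two children and, for each $b$, every way to concatenate the at most $2t$ paths into at most $t$. The new state depends only on the two old states and on the concatenations. Disjointness is preserved because the two children are disjoint. We may assume $t\le n$, so the total time is $N^{O(h(t+p))}$.

At the root, list the stored solutions that have exactly one path for each $b$. By induction, the state induced by $(\tilde P_b)$ is found at every cluster. The solution stored for its root state has the same ends, rounded lengths and rounded sums. It therefore satisfies (a) and (b).
\end{proof}

The Euclidean case of Lemma~\ref{lem:light} is Arora's patching argument~\cite{Arora}. We include a proof because we need paths with fixed ends.

\begin{proof}[Proof of Lemma~\ref{lem:light}]
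Suppose that a step $u\to v$ and a later step $u'\to v'$ of a path both leave a cluster $C$. An {\em exchange} replaces them by $u\to u'$ and $v\to v'$, and reverses the part in between. It keeps the ends of the path and removes two crossings of $C$. It does not increase the number of crossings of any other cluster $C'$. Indeed, by laminarity, either $u,u'$ or $v,v'$ lie on the same side of $C'$. If the other new step crosses $C'$, then so did one of the old steps.

{\em Treewidth $w$.} Compute a rooted tree decomposition of width $w$~\cite{Bod}. For each $x\in X$, attach a new leaf with bag $\{x\}$ below a bag containing $x$. Make the tree binary by duplicating bags. The new leaves inherit a hierarchy, in which each cluster is separated in the graph from the rest of $X$ by one bag.

Among the shortest reorderings of $P$, take one with the fewest crossings in total. Suppose that $w+2$ of its steps leave some cluster. Then two of them have shortest paths through the same vertex of the bag. By the triangle inequality their exchange does not increase the length, a contradiction. So this reordering is $(w+2)$-light.

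{\em Excluded minor.} Cohen-Addad, Le, Pilipczuk and Pilipczuk~\cite{CLPP} give a randomized polynomial-time embedding of any edge-weighted graph that excludes a fixed minor into a host graph, with the following guarantees. No distance shrinks, and each distance grows by a factor of at most $1+\omega$ in expectation. The treewidth of the host is polynomial in $1/\omega$, $\log N$ and the logarithm of the ratio of largest to smallest distance.

Let $\Delta=\diam X$, which we may assume is positive. First clip all edge lengths to $[\omega\Delta/N^2,\Delta]$. This shrinks no distance within $X$, and lengthens $P$ by at most $\omega\Delta$. Embed the clipped graph, find a tree decomposition of the host of polylogarithmic width~\cite{BGHK}, and apply the previous case. The reordering is no longer than $P$ is in the host. So its expected excess is at most $\omega\,d(P)+2\omega\Delta$, and halving $\omega$ gives the claim.

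{\em Euclidean dimension $\kappa$.} Rescale so that $\diam X=4\kappa n/\omega$, and round the points to $\mathbb Z^\kappa$. This changes the length of any path by at most $\sqrt\kappa\,n$. Take the least integers $K$ and $a$ with $2^K>\diam X+1$ and $2^a\ge\kappa/\omega$, and draw $z$ uniformly from $\{0,\ldots,2^K-1\}^\kappa$. For $0\le j\le K$, the hyperplanes $x_i\equiv z_i+\frac12\pmod{2^j}$ cut space into {\em $j$-cells}. The clusters are the point sets of these cells, together with unions of at most $2^\kappa$ cells that make the tree binary. Inside a $0$-cell we use the singletons and the prefixes of a fixed order.

Draw $P$ as a polygonal curve. Bend it by an arbitrarily small amount so that it crosses the half-integer hyperplanes one at a time. At each crossing insert two coincident auxiliary vertices, one assigned to the $0$-cell on each side. Call the step between them a {\em link}. If $P$ has rounded length $\Lambda$, there are at most $\sqrt\kappa\,\Lambda$ links.

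For $j=0,\ldots,K$ in turn, split each facet of each $j$-cell into $2^{a(\kappa-1)}$ half-open {\em patches} of side $2^{j-a}$. While a patch holds at least three links, two of them have the same direction, and we exchange them. This adds length at most $2\sqrt\kappa\,2^{j-a}$. The new steps are not links, and each stays inside one $j$-cell. So after stage $j$ only links cross a $j$-cell, and at most $4\kappa2^{a(\kappa-1)}$ of them do. Later exchanges do not increase this number of crossings.

To bound the added length, fix a hyperplane $\Pi$ orthogonal to axis $i$, and fix all coordinates of $z$ other than $z_i$. This fixes the patches on $\Pi$, which are nested across stages. Let $c_j$ be the number of exchanges made on $\Pi$ in stage $j$ in the event that $\Pi$ bounds $j$-cells. In that event it also bounds all smaller cells, and each stage reduces a crowded patch to one or two links according to parity. So $c_j$ is determined by the initial numbers of links in the patches, and does not depend on $z_i$. Also $\sum_jc_j$ is at most half the number of links on $\Pi$. The event has probability $2^{-j}$, so $\Pi$ adds expected length at most $2\sqrt\kappa\,2^{-a}\sum_jc_j$. Summing over $\Pi$ gives at most $\kappa2^{-a}\Lambda\le\omega\Lambda$.

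Finally, delete the auxiliary vertices. In each $0$-cell, move all points other than the ends of $P$ to the position of one of them, in the fixed order. Neither operation increases the rounded length or the number of crossings of a cell. The resulting path is $t$-light for some $t$ depending only on $\kappa$ and $\omega$. After undoing the rounding, its expected excess is at most $\omega\,d(P)+4\sqrt\kappa\,n\le\omega(d(P)+\diam X)$.
\end{proof}

\section{Conclusion}
We have not improved the approximation ratio in general metrics. There, the list of Lemma~\ref{lem:list} can be computed with an NP oracle, by searching for a path system with each possible root state. So in every metric, a $(1+\epsilon)$-approximate adaptive policy can be run in polynomial time with an NP oracle. Whether the deterministic ratio $2$ can be matched without one remains open. The exponent of our running time grows very quickly with $1/\epsilon$, and we do not know whether stochastic knapsack cover has a fully polynomial scheme.

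\begin{thebibliography}{99}\small
\bibitem{Arora} S.~Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. {\em J. ACM} 45(5), 1998.
\bibitem{BGK} A.~Bhalgat, A.~Goel and S.~Khanna. Improved approximation results for stochastic knapsack problems. {\em SODA}, 2011.
\bibitem{Bod} H.~L.~Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. {\em SIAM J. Comput.} 25(6), 1996.
\bibitem{BGHK} H.~L.~Bodlaender, J.~R.~Gilbert, H.~Hafsteinsson and T.~Kloks. Approximating treewidth, pathwidth, frontsize, and shortest elimination tree. {\em J. Algorithms} 18(2), 1995.
\bibitem{CLPP} V.~Cohen-Addad, H.~Le, M.~Pilipczuk and M.~Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth with expected multiplicative distortion arbitrarily close to 1. {\em FOCS}, 2023. arXiv:2304.07268.
\bibitem{De} A.~De. Boolean function analysis meets stochastic optimization: an approximation scheme for stochastic knapsack. {\em SODA}, 2018. arXiv:1712.00918.
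\bibitem{DHK} A.~Deshpande, L.~Hellerstein and D.~Kletenik. Approximation algorithms for stochastic submodular set cover with applications to Boolean function evaluation and min-knapsack. {\em ACM Trans. Algorithms} 12(3), 2016.
\bibitem{ENS} A.~Ene, V.~Nagarajan and R.~Saket. Approximation algorithms for stochastic $k$-TSP. arXiv:1610.01058, 2016.
\bibitem{Esseen} C.-G.~Esseen. On the concentration function of a sum of independent random variables. {\em Z. Wahrscheinlichkeitstheorie verw. Gebiete} 9, 1968.
\bibitem{FL} W.~Fernandez de la Vega and G.~S.~Lueker. Bin packing can be solved within $1+\epsilon$ in linear time. {\em Combinatorica} 1(4), 1981.
\bibitem{FLX} H.~Fu, J.~Li and P.~Xu. A PTAS for a class of stochastic dynamic programs. {\em ICALP}, 2018.
\bibitem{Garg} N.~Garg. Saving an epsilon: a 2-approximation for the $k$-MST problem in graphs. {\em STOC}, 2005.
\bibitem{HKMOS} N.~Halman, D.~Klabjan, M.~Mostagir, J.~Orlin and D.~Simchi-Levi. A fully polynomial-time approximation scheme for single-item stochastic inventory control with discrete demand. {\em Math. Oper. Res.} 34(3), 2009.
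\bibitem{JLLS} H.~Jiang, J.~Li, D.~Liu and S.~Singla. Algorithms and adaptivity gaps for stochastic $k$-TSP. {\em ITCS}, 2020. arXiv:1911.02506.
\bibitem{JZ} Z.~Jiang and H.~Zhao. An FPTAS for stochastic unbounded min-knapsack problem. arXiv:1903.00547, 2019.
\bibitem{LY} J.~Li and W.~Yuan. Stochastic combinatorial optimization via Poisson approximation. {\em STOC}, 2013. arXiv:1211.1149.
\bibitem{LSS} Y.~P.~Liu, A.~Sah and M.~Sawhney. A Gaussian fixed point random walk. {\em ITCS}, 2022.
\bibitem{PY} C.~H.~Papadimitriou and M.~Yannakakis. The traveling salesman problem with distances one and two. {\em Math. Oper. Res.} 18(1), 1993.
\bibitem{Sitters} R.~Sitters. Polynomial time approximation schemes for the traveling repairman and other minimum latency problems. {\em SODA}, 2014.
\end{thebibliography}

\end{document}
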